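\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introA}{Theorem~\ref{thm:unique}}
\newtheorem*{introB}{Theorem~\ref{thm:local}}
\newtheorem*{introC}{Theorem~\ref{thm:density}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\err}{err}

\title[Uniqueness and sharp stability of the Leech lattice]{Uniqueness and
sharp stability of the Leech lattice among all packings}
\author{Claude}
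\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sphere packing in $\R^{24}$ falls short of the Leech
lattice by a well-defined number of spheres, which is a nonnegative integer or
infinity, and that this number is zero only for the Leech lattice itself. We
also prove that a packing whose density is within $\eps$ of the optimum agrees
with a copy of the Leech lattice on a typical ball of radius $R$, up to a mean
error of $O(\eps R)$ per sphere. This bound is sharp for all small $\eps$ and
large $R$. It gives crystalline order up to distances of order $1/\eps$, where
the previous range was less than $\log(1/\eps)$. The same results hold for
$E_8$.
\end{abstract}

\maketitle

\section{Introduction}

Once the greatest density of a sphere packing in $\R^n$ is known, there remains
the problem of describing the packings that reach it or come close to it. We
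study this problem in $\R^{24}$. A \emph{packing} will be a set
$X\subset\R^{24}$ whose points are at distance at least $2$ from each other,
and its density will be measured in points per unit volume. The Leech lattice
$\Lambda_{24}$ is a packing of density $1$. A \emph{copy} of $\Lambda_{24}$ is
its image under an isometry of $\R^{24}$, which need not fix the origin.

Cohn and Kumar \cite{CK} proved that $\Lambda_{24}$ is the unique densest
lattice in $\R^{24}$. After Viazovska's solution of the sphere packing problem
in $\R^8$ \cite{V}, Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV}
proved that no packing in $\R^{24}$ is denser than $\Lambda_{24}$, and that it
is the unique densest periodic packing. Recently Cohen, Cohn, and Viazovska
\cite[Theorem~4.1]{CCV} extended uniqueness to isometry-invariant point
processes.

Each of these uniqueness theorems assumes some homogeneity, because density
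does not notice the removal of a few spheres. To do without such an assumption
one must count more accurately. Define the \emph{deficit} of $X$ at radius $R$
by
\[
D_R(X)=R^{24}-\sum_{p\in X}e^{-\pi|p|^2/R^2}.
\]
The first term is the integral of the Gaussian, and Poisson summation shows
that $D_R(X)\to0$ as $R\to\infty$ for every periodic packing of density $1$.
Thus, the following theorem contains the uniqueness theorems of \cite{CK} and
\cite{CKMRV}. (Our main theorems carry the numbers of the places where they are
proved.)

\begin{introA}
For every packing $X\subset\R^{24}$, the limit
$D(X)=\lim_{R\to\infty}D_R(X)$ exists and lies in
$\{0,1,2,\dots\}\cup\{\infty\}$. It is $0$ if and only if $X$ is a copy of the
Leech lattice. It is finite if and only if $X$ arises from a copy by deleting
finitely many points, displacing the others by a square-summable family of
vectors, and inserting finitely many points. In that case $D(X)$ is the number
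deleted minus the number inserted.
\end{introA}

We will deduce this from a stability estimate. For a copy $L$ and a point
$p\in X\cup L$, let
\[
\gap_{X,L}(p)=\min\{1,\ \dist(p,X)+\dist(p,L)\}
\]
be the truncated distance from $p$ to the other set. It records missing and
extra spheres as well as displaced ones.

\begin{introB}
There are constants $C$ and $R_0$ such that for every packing
$X\subset\R^{24}$ and every $R\ge R_0$, some copy $L$ of the Leech lattice
satisfies
\[
\sum_p\gap_{X,L}(p)\le CR\Big(D_R(X)+\frac1R\Big)
\quad\text{and}\quad
\max_p\,\gap_{X,L}(p)\le C\Big(D_R(X)+\frac1R\Big),
\]
where $p$ ranges over the points of $X\cup L$ with $|p|\le R$.
\end{introB}

In particular, if $D_R(X)=o(R^{23})$, then all but a vanishing proportion of
the spheres within distance $R$ of the origin are close to a single copy of
$\Lambda_{24}$. This fails if $o$ is replaced with $O$.

To state the corresponding result for density, define the mean and maximal
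errors of $X$ on the ball $B(x,R)$ by
\[
\err_1(x,R)=\inf_L\frac1{R^{24}}\sum_p\gap_{X,L}(p)
\quad\text{and}\quad
\err_\infty(x,R)=\inf_L\,\max_p\,\gap_{X,L}(p),
\]
where $p$ ranges over $(X\cup L)\cap B(x,R)$ and an empty maximum is $0$.

\begin{introC}
There is a constant $C$ with the following property. Let $U\subset\R^{24}$ be a
convex body containing a ball of radius $T\ge1$, let $\eps\ge0$, and let $X$ be
a packing with at least $(1-\eps)\vol(U)$ points in $U$. Then for all $R\ge1$,
\begin{align*}
\frac1{\vol(U)}\int_U\err_1(x,R)\,dx&\le CR\Big(\eps+\frac1T\Big),\\
\frac1{\vol(U)}\int_U\err_\infty(x,R)\,dx&\le CR^{24}\Big(\eps+\frac1T\Big).
\end{align*}
\end{introC}

Letting $T\to\infty$ shows that in a packing of density at least $1-\eps$, the
two errors are on average $O(\eps R)$ and $O(\eps R^{24})$.
Section~\ref{sec:examples} shows that the worst cases are indeed of order
$\min\{1,\eps R\}$ and $\min\{1,\eps R^{24}\}$. Hence such a packing looks like
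a single crystal on most balls of radius much less than $1/\eps$, and in
general no further. The theorem also applies to finite packings: a densest
packing in a large container consists mostly of crystals whose size is
proportional to that of the container.

The closest earlier work is by B\"or\"oczky, Radchenko, and Ramos \cite{BRR}.
For lattices they proved stability with the optimal linear rate. For periodic
packings of density at least $1-\eps$, they considered windows of size
$R_\eps=|\log\eps|/\log|\log\eps|$. They showed that outside a proportion
$O(R_\eps^{-1/2})$ of these windows, the packing is within Hausdorff distance
$\eps^{1/4-o(1)}$ of a subset of a copy, which omits a proportion
$O(R_\eps^{-1/2})$ of the points \cite[Theorems~1.5 and~1.6]{BRR}. They also
gave extensions to general packings, asked whether the distance can be reduced
to $O(\eps^{1/4})$, and observed that the windows can never be larger than
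order $1/\eps$. Theorem~\ref{thm:density} reaches that size. By Markov's
inequality it also answers their question: outside a proportion
$O(R_\eps^{-1})$ of their windows the distance is $\eps^{1-o(1)}$, and no
points are omitted.

The auxiliary function of \cite{CKMRV} shows that a dense packing is close to a
copy of $\Lambda_{24}$ near most points, and the obvious plan is to patch these
copies together. That plan stops at radius $\eps^{-1/2}$, because over a
distance $R$ the orientation may drift by $\eps R$ and the position by
$\eps R^2$. Beyond that radius one must allow for dislocations, which prevent
us from labeling the spheres by lattice points. There is then no deformation to
which one could apply the rigidity estimates of Kohn \cite{K} or Friesecke,
James, and M\"uller \cite{FJM}. Our main tool is a rigidity inequality that
needs no labeling (Theorem~\ref{thm:rigidity}). It holds for every lattice in
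every dimension $n\ge2$. For related work on polycrystals in other models, see
\cite{LL}, \cite{FKS}, and \cite{KZ}.

We use the auxiliary function as a black box, so we do not give a new proof of
the density bound. Our constants are not explicit, because one step relies on
compactness. No further computer calculations are needed.
Section~\ref{sec:E8} treats $E_8$, and Appendix~\ref{app:background} states the
results that we quote.

\section{Outline of proof}

We first attach to a packing $X$ a nonnegative function $q$ on $\R^{24}$, its
energy density, which measures how far $X$ is from equality in the linear
programming bound of Cohn and Elkies \cite{CE} near each point. We show that
near $x$ the packing is within $O(q(x))$ of a copy $L_x$. The dependence is
linear because the auxiliary function has a simple root at $2$ and the contact
graph of $\Lambda_{24}$ is infinitesimally rigid.

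Next we localize the linear programming bound, to show that the total energy is
at most a constant times the deficit. A direct localization would have an error
of order $R^{22}$ spheres. We bound the error terms by the energy itself, which
reduces the error to less than one sphere.

The main step is to show that the field $x\mapsto L_x$ is nearly constant. We
replace $L_x$ with the plane waves whose frequencies are short vectors in its
dual lattice. The lengths of these frequencies do not depend on the orientation
of $L_x$, so the waves solve a Helmholtz equation up to an error $O(q)$. After
averaging over balls of radius $\sqrt r$, each wave is therefore transported
along straight lines for a distance $r$, even through defects. (In optics this
is the paraxial approximation.) Transport in several directions lets us pass
from a ball of radius $r$ to one of radius $2r$ while improving the
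approximation, and we iterate.

The outcome is a pointwise bound for $\gap_{X,L}$ by a Riesz potential of $q$,
from which all three theorems follow.

\section{Notation}\label{sec:notation}

We write $B(x,r)$ for the closed ball, $\partial_k$ for the derivative
$\ip{k}{\nabla}$, and $|\cdot|$ for the Euclidean or operator norm. The Fourier
transform is $\widehat f(\xi)=\int f(x)e^{-2\pi i\ip{x}{\xi}}\,dx$. The
notation $a\lesssim b$ or $a=O(b)$ means $|a|\le Cb$, where $C$ depends only on
the lattice and on functions that are fixed once and for all. It never depends
on the packing. We fix a smooth, radial function $\chi\ge0$ with integral $1$
and support in the unit ball, and in $\R^n$ we set
$\chi_s(x)=s^{-n}\chi(x/s)$.

A discrete set is identified with its counting measure. Given a packing $X$, we
let $\mu=X-dx$, so that $\int\varphi\,d\mu=\sum_{p\in X}\varphi(p)-\int\varphi$.
The set of minimal vectors of $\Lambda_{24}$ is $\cM$, and $f$ is the auxiliary
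function from Theorem~\ref{thm:magic}.

Let $\bar\gamma$ denote the linear part of an isometry $\gamma$. For two copies
$L$ and $L'$ of a lattice, a point $x$, and $s\ge1$, set
\[
d_{x,s}(L,L')=\min\Big\{1,\ \min_{\gamma L=L'}
\big(|\gamma x-x|+s|\bar\gamma-I|\big)\Big\}
\quad\text{and}\quad d_x=d_{x,1}.
\]
Each $d_{x,s}$ is a metric, in which the space of copies is compact. Directly
from the definition,
\begin{equation}\label{eq:metrics}
d_x\le d_{x,s}\le s\,d_x
\quad\text{and}\quad
d_{y,s}\le\big(1+|x-y|/s\big)\,d_{x,s},
\end{equation}
and for $p\in L$,
\begin{equation}\label{eq:move}
\min\{1,\dist(p,L')\}\le(1+|p-x|)\,d_x(L,L').
\end{equation}

\section{Local structure}\label{sec:local}

In this section we define the energy density and construct the copies $L_x$.

\subsection{A first approximation}

Fix a radial Schwartz function $g\ge0$ such that $g(0)>0$, $\widehat g$ is
supported in the unit ball, and $\widehat g^{\,2}\le\widehat f$. Since
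$\widehat f(0)=1$, a small multiple of the square of the Fourier transform of a
narrow bump function will do. For $\rho>0$, let
\[
q_\rho(x)=\sum_{\substack{y,z\in X\cap B(x,\rho)\\ y\ne z}}|f(y-z)|
+\int_{B(x,\rho)}(g*\mu)^2 .
\]
This quantity increases with $\rho$ and is bounded in terms of $\rho$ alone.
The following lemma adapts the uniqueness argument of \cite[\S8]{CE}; compare
\cite{BRR} and \cite{CCV}.

\begin{lemma}\label{lem:compact}
Let $\eta,r>0$. If $\rho$ is sufficiently large, then whenever
$q_\rho(x)\le1/\rho$ there is a copy $L$ with $\gap_{X,L}\le\eta$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $X_i$ with $x=0$ and $\rho_i\to\infty$. A
subsequence converges locally to a packing $Y$, and it suffices to show that
$Y$ is a copy. In the limit, $f(y-z)=0$ for all distinct $y,z\in Y$, and $g*Y$
is the constant $\widehat g(0)>0$. Integrating over large balls shows that $Y$
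has density $1$.

All squared distances in $Y$ are even integers. By polarization, if $y_0\in Y$
then $Y-y_0$ generates an even lattice $M$, which has full rank because $Y$ has
positive density. The square of its covolume is a positive integer, and
$Y\subseteq y_0+M$, so the covolume is $1$. If $M$ had a vector $v$ with
$|v|^2=2$, then $Y$ and $Y+v$ would be disjoint subsets of $y_0+M$, both of
density $1$, which is impossible. Hence $y_0+M$ is a copy of $\Lambda_{24}$. By
Poisson summation $g*(y_0+M)=\widehat g(0)=g*Y$, and because $g\ge0$ and
$g(0)>0$ we conclude that $Y=y_0+M$.
\end{proof}

\subsection{Infinitesimal rigidity}

A \emph{flex} of $P\subset\Lambda_{24}$ is a map $w\colon P\to\R^{24}$ such
that $\ip{w(p)-w(p')}{p-p'}=0$ whenever $|p-p'|=2$. It is \emph{trivial} if
$w(p)=Ap+a$ with $A$ skew-symmetric. The next proof follows the method of
\cite[\S\S2--3]{CJKT}, and is close to the proof in \cite[\S9]{CK} that
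$\Lambda_{24}$ is perfect.

\begin{lemma}\label{lem:star}
Every flex of $\cM\cup\{0\}$ is trivial.
\end{lemma}

\begin{proof}
We may assume $w(0)=0$. For $u,v\in\cM$ let
$[u,v]=\ip{w(u)}{v}+\ip{u}{w(v)}$. Then $[u,v]=0$ if $\ip uv$ is $4$ or $2$.
Furthermore, every linear relation $\sum c_uu=0$ yields
$\sum c_uc_v[u,v]=0$. The relations $u+(-u)=0$ and $u+v-(u+v)=0$ show that
$[u,v]=0$ if $\ip uv$ is $-4$ or $-2$.

Suppose $\ip uv=0$. There are $44$ vectors $z\in\cM$ with
$\ip zu=\ip zv=2$, and they fall into pairs with sum $u+v$. Choose two such
pairs $\{u_i,v_i\}$, $i=2,3$, and let $\{u_1,v_1\}=\{u,v\}$. Vectors from
different pairs have inner product $2$, because
$\ip{u_i}{u_j}+\ip{u_i}{v_j}=4$ and each term is at most $2$. The relation
$u_i+v_i-u_j-v_j=0$ therefore gives $[u_i,v_i]+[u_j,v_j]=0$ for $i\ne j$, and
so $[u,v]=0$. Thus, $[u,v]=0$ whenever $\ip uv$ is even.

Let $\Phi\subset\cM$ consist of the vectors of shape
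$(\pm4,\pm4,0^{22})/\sqrt8$. They span $\R^{24}$ and have even inner products.
If $\sum_{u\in\Phi}c_uu=0$, then
$\ip{\sum c_uw(u)}{v}=-\ip{\sum c_uu}{w(v)}=0$ for all $v\in\Phi$. Hence $w$
agrees on $\Phi$ with a linear map, which must be skew-symmetric, and after
subtracting it we have $w=0$ on $\Phi$.

For any other $u\in\cM$, the vector $w(u)$ is now orthogonal to $u$ and to each
$v\in\Phi$ for which $\ip uv$ is even. We claim that these vectors span
$\R^{24}$. If $u$ has shape $(\pm2^8,0^{16})/\sqrt8$, use the $v$ supported
inside or outside the support of $u$. In the remaining case, permute
coordinates and change signs so that $u=(3,1,\dots,1)/\sqrt8$. The vectors
$4(e_1+e_j)/\sqrt8$ with $j>1$ have inner product $2$ with $u$, and they span
the hyperplane $x_1=x_2+\dots+x_{24}$, which does not contain $u$. Thus $w=0$.
\end{proof}

\begin{proposition}\label{prop:linear}
There is a $\rho_0$ such that for every packing $X$ and every $x$, some copy
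$L$ satisfies $\gap_{X,L}\lesssim q_{\rho_0}(x)$ on $B(x,10)$.
\end{proposition}

\begin{proof}
Choose a finite set $P_0\subset\Lambda_{24}$ that contains
$\Lambda_{24}\cap B(0,20)$ and is connected by steps in $\cM$, and let
$P=P_0+(\cM\cup\{0\})$. A flex of $P$ is trivial on each star
$p+(\cM\cup\{0\})$ with $p\in P_0$. The stars at $p$ and $p+u$, for $u\in\cM$,
share an affinely spanning set. Indeed, by symmetry we may take
$u=4(e_1+e_2)/\sqrt8$, and then both contain $p$ and the points
$p+4(e_i\pm e_j)/\sqrt8$ with $i\le2<j$. Hence every flex of $P$ is trivial.

Choose $r$ with $P\subset B(0,r-2)$, a small $\eta>0$, and $\rho_0\ge r+1$ as
in Lemma~\ref{lem:compact}. If $q_{\rho_0}(x)>1/\rho_0$ there is nothing to
prove. Otherwise, after applying an isometry we may assume that $|x|\le\sqrt2$
and $\gap_{X,\Lambda_{24}}\le\eta$ on $B(x,r)$. For $p\in P$, let $y_p$ be the
point of $X$ within $\eta$ of $p$. Since $f'(2)\ne0$, whenever $|p-p'|=2$ we
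have
\[
0\le|y_p-y_{p'}|-2\lesssim|f(y_p-y_{p'})|\le q_{\rho_0}(x).
\]
Choose an isometry $\gamma$ that minimizes $\sum_{p\in P}|w(p)|^2$, where
$w(p)=\gamma^{-1}y_p-p$. Then $\max|w|\lesssim\eta$, and $w$ is orthogonal to
all trivial flexes. By linear algebra and Taylor's theorem,
\[
\max|w|\lesssim\sum_{|p-p'|=2}|\ip{w(p)-w(p')}{p-p'}|
\lesssim q_{\rho_0}(x)+\max|w|^2 .
\]
For small $\eta$ we can absorb the last term. Every point of $X$ in $B(x,10)$
is some $y_p$, and every point of $\gamma\Lambda_{24}$ in that ball is some
$\gamma p$ with $p\in P$. Thus $L=\gamma\Lambda_{24}$ works.
\end{proof}

\subsection{A field of lattices}

\begin{lemma}\label{lem:twocopies}
If $L$ and $L'$ are copies and every point of $L\cap B(x,4)$ is within $\eta$
of $L'$, then $d_x(L,L')\lesssim\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta$ is small. Choose $p\in L$ within $\sqrt2$ of $x$, and a
basis $v_1,\dots,v_{24}$ of $L-p$ consisting of minimal vectors. Let $p'$ and
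$p'+v_i'$ be the points of $L'$ nearest to $p$ and $p+v_i$. The Gram matrices
of $(v_i)$ and $(v_i')$ are integral and differ by $O(\eta)$, so they are
equal. The isometry taking $p$ to $p'$ and $p+v_i$ to $p'+v_i'$ maps $L$ into
$L'$, and onto it because the covolumes agree. It moves the points of $B(x,1)$
by $O(\eta)$.
\end{proof}

Define the \emph{energy density} of $X$ by $q=q_{\rho_0+2}$; note that
$q\lesssim1$. For each $x$, round $x$ to a nearest point of $\frac15\Z^{24}$,
which moves it by less than $1/2$, and let $L_x$ be the copy that
Proposition~\ref{prop:linear} provides at that point. If $|x-y|\le1$, then both
$L_x$ and $L_y$ are within $O(q(x))$ of $X$ on $B(x,8)$, in the sense of
$\gap$. Hence Lemma~\ref{lem:twocopies} gives
\begin{equation}\label{eq:field}
d_x(L_x,L_y)\lesssim q(x)\qquad\text{if $|x-y|\le1$.}
\end{equation}
Passing through $L_x$ and using \eqref{eq:move}, we also see that for every
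copy $L$,
\begin{equation}\label{eq:gap}
\gap_{X,L}(p)\lesssim q(x)+d_x(L_x,L)
\qquad\text{if $p\in X\cup L$ and $|x-p|\le1$.}
\end{equation}

\section{Bounds for the energy}\label{sec:energy}

We now show that the deficit controls $q$. Call a Schwartz function $K$
\emph{neutral} if $\widehat K(\xi)=0$ whenever $|\xi|^2\in\{4,6,8,\dots\}$.
Both $f$ and $g$ are neutral. Let
$\|K\|=\sup_x(1+|x|)^{300}(|K(x)|+|\nabla K(x)|)$.

\begin{lemma}\label{lem:neutral}
If $K$ is neutral, then
$|K*\mu(x)|\lesssim\|K\|\int q(y)(1+|x-y|)^{-200}\,dy$.
\end{lemma}

\begin{proof}
By Poisson summation $K*L_x$ is the constant $\int K$, so
$K*\mu(x)=K*X(x)-K*L_x(x)$. Pair the points of $X$ with those of $L_x$ when
they are less than $1/2$ apart. The unpaired points have gap at least $1/2$,
and therefore
\begin{align*}
|K*\mu(x)|&\lesssim\|K\|\sum_{p\in X\cup L_x}
\frac{\gap_{X,L_x}(p)}{(1+|x-p|)^{300}}\\
&\lesssim\|K\|\int\frac{q(y)+d_y(L_y,L_x)}{(1+|x-y|)^{300}}\,dy,
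\end{align*}
where we have averaged \eqref{eq:gap} over $B(p,1)$. Let $t=|x-y|$, and divide
the segment from $x$ to $y$ into at most $1+t$ steps of length at most $1$. If
$x'$ and $x''$ are the ends of a step and $z$ is within $1/2$ of its midpoint,
then $d_y(L_{x'},L_{x''})\lesssim(1+t)q(z)$ by \eqref{eq:metrics} and
\eqref{eq:field}. Averaging over $z$ and summing gives
$d_y(L_y,L_x)\lesssim(1+t)^2\int_{B(x,t+1)}q$. The lemma follows by
interchanging the integrals.
\end{proof}

\begin{lemma}\label{lem:squares}
We can write $f=g*g+h*h+K$ with $h$ and $K$ real, radial, and neutral, and with
$\|K\|$ as small as we wish.
\end{lemma}

\begin{proof}
The function $F=\widehat f-\widehat g^{\,2}$ is nonnegative and vanishes on the
spheres $|\xi|^2=4,6,\dots$, so it vanishes on them to at least second order.
The smooth function
\[
Z(\xi)=\frac{\sin(\pi|\xi|^2/2)}{|\xi|^2(|\xi|^2-2)}
\]
has simple zeros on these spheres and no other zeros. Hence $F/Z^2$ is smooth
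and nonnegative. Let $\theta$ be a smooth, radial, compactly supported function
equal to $1$ near $0$, and for $T,\delta>0$ define
$\widehat h(\xi)=\theta(\xi/T)Z(\xi)\big(F(\xi)/Z(\xi)^2+\delta\big)^{1/2}$.
Then
\[
\widehat K(\xi)=\big(1-\theta(\xi/T)^2\big)F(\xi)-\delta\,\theta(\xi/T)^2Z(\xi)^2,
\]
which is small in any given Schwartz seminorm if we first take $T$ large and
then $\delta$ small.
\end{proof}

\begin{proposition}\label{prop:weighted}
There are constants $c,C>0$ such that for every packing and every Schwartz
function $\varphi\ge0$,
\[
c\int\varphi q\le-\int\varphi\,d\mu+C\int\omega q+C\int|\Delta^{13}\varphi|,
\]
where $\omega(x)=\sup_z|\nabla\varphi(x+z)|(1+|z|)^{-100}$.
\end{proposition}

\begin{proof}
Let $E=\int\omega q$. We have
\begin{equation}\label{eq:omega}
\omega(x+z)\le(1+|z|)^{100}\omega(x)
\quad\text{and}\quad
|\varphi(x+z)-\varphi(x)|\le(1+|z|)^{101}\omega(x).
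\end{equation}
The measure $|\mu|$ has bounded mass on unit balls. Thus, for neutral $K$,
Lemma~\ref{lem:neutral} gives
\begin{equation}\label{eq:neutralint}
\int\omega\,|K*\mu|\lesssim\|K\|E
\quad\text{and}\quad
\int\varphi\,|K*\mu|\,d|\mu|\lesssim\|K\|\Big(\int\varphi q+E\Big).
\end{equation}

Set $Q(K)=\int\varphi\,(K*\mu)\,d\mu$. We will compute $Q(f)$ in two ways.
First, since $f(0)=\widehat f(0)=1$ and $f\le0$ outside $B(0,2)$,
\begin{equation}\label{eq:Qone}
Q(f)=-\Sigma-\int(f*\varphi)\,d\mu,
\qquad\text{where}\quad
\Sigma=\sum_{\substack{y,z\in X\\y\ne z}}\varphi(y)|f(y-z)|.
\end{equation}
To compare $f*\varphi$ with $\varphi$, fix a radial Schwartz function $\kappa$
such that $\widehat\kappa$ is supported in the unit ball and equals $1$ near
$0$. The smooth radial function $\widehat f-\widehat\kappa$ vanishes at $0$, so
$f-\kappa=\Delta K_0$ with $K_0$ neutral. By \eqref{eq:neutralint},
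\[
\int\big((f-\kappa)*\varphi\big)\,d\mu
=-\sum_j\int\partial_j\varphi\,(\partial_jK_0*\mu)=O(E).
\]
Furthermore, $\varphi-\kappa*\varphi=J*\Delta^{13}\varphi$, where
$\widehat J=(1-\widehat\kappa)/(-4\pi^2|\xi|^2)^{13}$. All derivatives of
$\widehat J$ are integrable, so $J$ is continuous and rapidly decreasing, and
$|J|*|\mu|\lesssim1$. Therefore
\begin{equation}\label{eq:smoothing}
\int(f*\varphi)\,d\mu=\int\varphi\,d\mu+O\Big(E+\int|\Delta^{13}\varphi|\Big).
\end{equation}

Second, if $h$ is real, radial, and neutral, then
\[
Q(h*h)-\int\varphi\,(h*\mu)^2
=\int(h*\mu)(y)\int\big(\varphi(x)-\varphi(y)\big)h(x-y)\,d\mu(x)\,dy .
\]
The inner integral is $O(\|h\|\omega(y))$ by \eqref{eq:omega}, so the right
side is $O(\|h\|^2E)$. Apply this to the functions $g$ and $h$ in
Lemma~\ref{lem:squares}, and bound $Q(K)$ by \eqref{eq:neutralint}. Together
with \eqref{eq:Qone} and \eqref{eq:smoothing}, this yields
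\[
\Sigma+\int\varphi\,(g*\mu)^2\le-\int\varphi\,d\mu+C_1\|K\|\int\varphi q
+C_2\Big(E+\int|\Delta^{13}\varphi|\Big),
\]
where $C_2$ depends on $h$ and $K$ but $C_1$ does not.

Finally, $\varphi(x)\le\varphi(y)+O(\omega(x))$ for $y\in B(x,\rho_0+2)$, so the
definition of $q$ gives
$\int\varphi q\lesssim\Sigma+\int\varphi\,(g*\mu)^2+E$. We finish by fixing $h$
and $K$ with $\|K\|$ small enough to absorb the term containing it.
\end{proof}

We will use two weights $\varphi$.

\begin{lemma}\label{lem:gauss}
There is an $R_0$ such that for every packing and all $R\ge R_0$,
\[
\int q(x)e^{-\pi|x|^2/R^2}\,dx\lesssim D_R(X)+\frac1R .
\]
\end{lemma}

\begin{proof}
Let $\varphi(x)=e^{-\pi|x|^2/R^2}$, so that $-\int\varphi\,d\mu=D_R(X)$ and
$\int|\Delta^{13}\varphi|\lesssim R^{-2}$. If $|x|\le R^{5/4}$ and
$|z|\le R^{1/2}$, then $|\nabla\varphi(x+z)|\lesssim R^{-3/4}\varphi(x)$. Hence
$\omega(x)\lesssim R^{-3/4}\varphi(x)+R^{-50}$ for $|x|\le R^{5/4}$. For larger
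$x$, distinguishing whether $|z|\ge|x|/2$ gives
$\omega(x)\lesssim|x|^{-100}+e^{-|x|^2/(2R^2)}$. Since $q\lesssim1$, it follows
that $\int\omega q\lesssim R^{-3/4}\int\varphi q+R^{-2}$. Now apply
Proposition~\ref{prop:weighted} with $R$ large.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $U$ be a convex body containing a ball of radius $T\ge1$. If $X$ has at
least $(1-\eps)\vol(U)$ points in $U$, with $\eps\ge0$, then
$\int_Uq\lesssim(\eps+1/T)\vol(U)$.
\end{lemma}

\begin{proof}
Center the ball at $0$, and let $N_t$ be the set of points within $t$ of
$\partial U$. Up to a null set, $N_t$ lies between $\max\{0,1-t/T\}U$ and
$(1+t/T)U$. Thus, for $t\ge1$,
\begin{equation}\label{eq:collar}
\vol(N_t\cap U)\lesssim\frac tT\vol(U)
\quad\text{and}\quad
\vol(N_t)\lesssim\frac{t^{24}}T\vol(U).
\end{equation}
Let $\varphi=1_U*\chi$, which agrees with $1_U$ outside $N_1$. Then
$-\int\varphi\,d\mu\le\eps\vol(U)+O(\vol(N_2))$, the function
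$\Delta^{13}\varphi$ is bounded and supported in $N_1$, and
$\omega(x)\lesssim(1+\dist(x,\partial U))^{-100}$. The lemma follows from
Proposition~\ref{prop:weighted}, \eqref{eq:collar}, and $q\lesssim1$.
\end{proof}

\section{Rigidity of lattice fields}\label{sec:rigidity}

Here the packing plays no role, and we work with an arbitrary lattice
$\Lambda\subset\R^n$, where $n\ge2$. Copies are copies of $\Lambda$. Let
$x\mapsto L_x$ be a Borel map from $\R^n$ to the space of copies, and let $e$
be a bounded Borel function such that
\begin{equation}\label{eq:hyp}
d_x(L_x,L_y)\le e(x)\qquad\text{if $|x-y|\le1$.}
\end{equation}

\begin{theorem}\label{thm:rigidity}
For every $x_0$ and every $R\ge1$, there is a copy $L$ such that for all
$x\in B(x_0,R)$,
\[
d_x(L_x,L)\lesssim\int_{B(x_0,120R)}\frac{e(y)}{(1+|x-y|)^{n-1}}\,dy .
\]
The implied constant depends only on $\Lambda$.
\end{theorem}

\subsection{Plane waves}

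Fix a basis $k_1,\dots,k_n$ of the dual lattice $\Lambda^*$, and let $\cK$
consist of the vectors $k_i$ and the sums $k_i+k_j$ with $i<j$. A \emph{basis
in $\cK$} is a subset of $\cK$ that is a $\Z$-basis of $\Lambda^*$.

\begin{lemma}\label{lem:transverse}
There is a $c_0\in(0,1)$ such that for every unit vector $\nu$, some basis $S$
in $\cK$ satisfies $|\ip k\nu|\ge c_0|k|$ for all $k\in S$.
\end{lemma}

\begin{proof}
Choose $j$ to maximize $m=|\ip{k_j}\nu|$, which is bounded below. For each
$i\ne j$, one of $k_i$ and $k_i+k_j$ has inner product at least $m/2$ with
$\nu$ in absolute value. These vectors and $k_j$ form a basis.
\end{proof}

For a copy $L$ and $p\in L$, let $L^*$ be the dual of the lattice $L-p$. Fix a
smooth function $\zeta$ with $0\le\zeta\le1$ that equals $1$ near $0$. We take
its support so small that for each $k\in\cK$ and each copy $L$, at most one
$\xi\in L^*$ has $\xi-k$ in the support, and that any such $\xi$ satisfies
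$|\xi|=|k|$. This is possible because the vectors of $L^*$ have the same
discrete set of lengths as those of $\Lambda^*$. Define
\[
\psi_k^L(y)=\sum_{\xi\in L^*}\zeta(\xi-k)\,
e^{2\pi i(\ip{\xi}{y-p}-\ip{k}{y})},
\]
which does not depend on $p$. Note that $\psi_k^\Lambda=1$. The identity
$|\xi|=|k|$ is equivalent to
\begin{equation}\label{eq:helmholtz}
\cH_k\psi_k^L=0,\qquad\text{where}\quad\cH_k=\Delta+4\pi i\,\partial_k .
\end{equation}
Replacing $L$ with $\gamma L$ replaces $\xi$ with $\bar\gamma\xi$ and
$\ip\xi{y-p}$ with $\ip\xi{\gamma^{-1}y-p}$. Hence
\begin{equation}\label{eq:lipschitz}
|\psi_k^L(y)-\psi_k^{L'}(y)|+|\nabla\psi_k^L(y)-\nabla\psi_k^{L'}(y)|
\lesssim d_y(L,L').
\end{equation}

\begin{lemma}\label{lem:waves}
Let $L$ be a copy, $x\in\R^n$, $s\ge1$, and $d=d_{x,s}(L,\Lambda)$. For
$k\in\cK$ set $W_k=\chi_s*\psi_k^L$ and $Y_k=(W_k(x)-1,\,s\nabla W_k(x))$.
\begin{enumerate}
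\item We have $|Y_k|\lesssim1$ and
$s^2|\nabla^2W_k(x)|+s^3|\nabla^3W_k(x)|\lesssim|Y_k|^2$.
\item There are a vector $u$ and a real matrix $\Omega$ with
$|u|+s|\Omega|\le d$ such that
\[
Y_k=2\pi i\,(\ip ku,\,s\Omega^{t}k)+O(d^2)
\]
for all $k\in\cK$, and such that every isometry $\gamma_1$ satisfies
\[
d_{x,s}(L,\gamma_1^{-1}\Lambda)\lesssim
|x+u-\gamma_1x|+s|I+\Omega-\bar\gamma_1|+d^2 .
\]
\item For every basis $S$ in $\cK$, we have $d\lesssim\sum_{k\in S}|Y_k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $W_k=0$, or $\psi_k^L$ consists of a single term $\xi$, and then
$W_k=\widehat\chi(z)\psi_k^L$ with $z=s(\xi-k)$. In the latter case
$s^j|\nabla^jW_k|=|2\pi z|^j|W_k|$, which is bounded because $\widehat\chi$
decays rapidly. If $|Y_k|\le1/2$, then $|W_k|\ge1/2$ and so
$|z|\lesssim|Y_k|$. This proves (1).

For (2), we take $u=0$ and $\Omega=0$ unless $d$ is below a small constant. If
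it is, let $\gamma$ be the isometry with $\gamma L=\Lambda$ that attains $d$
(it is unique when the constant is small), and set $u=\gamma x-x$ and
$\Omega=\bar\gamma-I$. Then $\xi=\bar\gamma^{t}k$, and
\[
W_k(y)=\widehat\chi(s\Omega^{t}k)\,e^{2\pi i\ip{k}{\gamma y-y}}.
\]
The expansion of $Y_k$ follows from $\widehat\chi(z)=1+O(|z|^2)$. The last
assertion follows because $\gamma_1^{-1}\gamma$ maps $L$ to
$\gamma_1^{-1}\Lambda$.

For (3), we may assume that $\delta=\sum_{k\in S}|Y_k|$ is small. Then for each
$k\in S$ there is a $\xi_k\in L^*$ with $s|\xi_k-k|\lesssim\delta$. The inner
products between vectors of bounded length in $L^*$ or $\Lambda^*$ lie in a
fixed finite set, so $(\xi_k)_{k\in S}$ has the same Gram matrix as $S$. Hence
there is an orthogonal map $\Theta$ with $\Theta\xi_k=k$ and
$s|\Theta-I|\lesssim\delta$. Comparing covolumes shows that
$\Theta L^*=\Lambda^*$, and so $\gamma y=\Theta(y-p)$ maps $L$ to $\Lambda$.
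For $k\in S$ we have
$e^{2\pi i\ip k{\gamma x-x}}=W_k(x)/|W_k(x)|=1+O(\delta)$. Since $S$ is a basis
of $\Lambda^*$, the vector $\gamma x-x$ is within $O(\delta)$ of $\Lambda$.
Composing $\gamma$ with a translation in $\Lambda$ gives $d\lesssim\delta$.
\end{proof}

\begin{lemma}\label{lem:constant}
For all copies $L$ and $L'$ and all $r\ge1$, we have
$d_{x,r}(L,L')\lesssim r^{-n}\int_{B(x,r)}d_y(L,L')\,dy$.
\end{lemma}

\begin{proof}
We may assume $L'=\Lambda$. By \eqref{eq:lipschitz},
$|\psi_k^L(y)-1|\lesssim d_y(L,\Lambda)$. Convolve $\psi_k^L-1$ with $\chi_r$
and with $r\nabla\chi_r$, and apply Lemma~\ref{lem:waves}(3) with $s=r$.
\end{proof}

\subsection{A Korn--Poincar\'e inequality}

The following lemma is a variant, with error terms, of the classical
Korn--Poincar\'e inequality in $L^1$ (see \cite{Str} and \cite{K}).

\begin{lemma}\label{lem:korn}
Let $u\colon B(0,2)\to\R^n$ be integrable, let $v_k$ be smooth real functions
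for $k\in\cK$, and set
\[
\tau=\sum_{k\in\cK}\int_{B(0,2)}\big(|\ip ku-v_k|+|\partial_kv_k|\big).
\]
Then $\int_{B(0,1)}|u(x)-Ax-a|\,dx\lesssim\tau$ for some skew-symmetric matrix
$A$ and vector $a$.
\end{lemma}

\begin{proof}
Write $U_k=\ip ku$ and $\delta_zF=F(\cdot+z)-F$. We will use a bounded number
of translations, with parameters $t$ and $t'$ so small that their total length
is less than $1/2$. Call a function \emph{small} if its $L^1$ norm is $O(\tau)$
on $B(0,1)$, and the same is true of the translates of it that occur.

The hypothesis implies that $\delta_{tk}U_k$ is small for $k\in\cK$. For
$i\ne j$, the identity $U_{k_i}=U_{k_i+k_j}-U_{k_j}$ then shows that
$\delta_{tk_j}\delta_{t'(k_i+k_j)}U_{k_i}$ is small. Moreover,
$\delta_{t'(k_i+k_j)}U_{k_i}-\delta_{t'k_j}U_{k_i}$ is a translate of
$\delta_{t'k_i}U_{k_i}$. Therefore $\delta_{tk_j}\delta_{t'k_j}U_{k_i}$ is
small for $i\ne j$, and clearly for $i=j$ as well. In other words,
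$\delta_{tk_j}\delta_{t'k_j}u$ is small for each $j$.

Let $P_j$ average the translations by $tk_j$ against a fixed narrow, smooth
probability density in $t$. Then $(1-P_j)^2u$ is small, and by telescoping so
is $u-\tilde u$, where
\[
\tilde u=\prod_{j=1}^n\big(2P_j-P_j^2\big)\,u .
\]
We have $\tilde u=\kappa*u$ for a fixed smooth function $\kappa$ with small
support. Let $E$ be the symmetric part of $\nabla\tilde u$. Then
\[
\ip k{Ek}=\partial_k\ip k{\tilde u}
=(\partial_k\kappa)*(U_k-v_k)+\kappa*\partial_kv_k,
\]
and these quantities determine $E$ by polarization. Hence $E$ and $\nabla E$
are $O(\tau)$ uniformly on $B(0,1)$. The identity
$\partial_j\partial_l\tilde u_i=\partial_jE_{il}+\partial_lE_{ij}-\partial_iE_{jl}$,
in Cartesian coordinates, shows that $\nabla^2\tilde u=O(\tau)$ there. We can
thus take $a=\tilde u(0)$ and let $A$ be the skew-symmetric part of
$\nabla\tilde u(0)$.
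\end{proof}

\subsection{Doubling the radius}

Fix a center $x_0$, write $B_t=B(x_0,t)$, and for $r\ge1$ define
\[
\eta(r)=\min_L\frac1{r^n}\int_{B_r}d_{x,\sqrt r}(L_x,L)\,dx
\quad\text{and}\quad
\sigma(r)=\frac1{r^{n-1}}\int_{B_{13r}}e .
\]
The minimum exists by compactness, and $\eta(r)\lesssim1$.

\begin{proposition}\label{prop:doubling}
For all $r\ge1$, we have $\eta(2r)\lesssim\eta(r)^{n/(n-1)}+\sigma(r)$.
\end{proposition}

\begin{proof}
Abbreviate $\eta=\eta(r)$, $\sigma=\sigma(r)$, $s=\sqrt r$, and
$\tau=\eta^{n/(n-1)}+\sigma$. We may assume that $\sigma\le1$ and, after
applying an isometry, that the minimum defining $\eta$ is attained by
$\Lambda$. Let $d(x)=d_{x,s}(L_x,\Lambda)$, and let $u(x)$ and $\Omega(x)$ be
as in Lemma~\ref{lem:waves}(2) for the copy $L_x$.

\emph{Step 1: the error term.} Set
\[
\beta(x)=\frac1{s^n}\int_{B(x,s)}\big(d_{x,s}(L_x,L_y)+s^2e(y)\big)\,dy .
\]
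If $|z|\le s$ and $N=\lceil s\rceil$, then \eqref{eq:metrics} and
\eqref{eq:hyp} give
$d_{x,s}(L_x,L_{x+z})\le2s\sum_{i=0}^{N-1}e(x+iz/N)$. Integrating over $x$ and
$z$ shows that
\begin{equation}\label{eq:beta}
\int_{B_{12r}}\beta\lesssim s^2\int_{B_{13r}}e=\sigma r^n .
\end{equation}

\emph{Step 2: the transport equation.} For $k\in\cK$ define
\[
\psi_k(y)=\int\chi(y-z)\,\psi_k^{L_z}(y)\,dz,\qquad
w_k=\chi_s*\psi_k,\qquad V_k=(w_k-1,\,s\nabla w_k).
\]
For any fixed $y_0$,
\[
\psi_k(y)-\psi_k^{L_{y_0}}(y)
=\int\chi(y-z)\big(\psi_k^{L_z}(y)-\psi_k^{L_{y_0}}(y)\big)\,dz .
\]
When we apply $\cH_k$, the terms in which no derivative falls on $\chi$ vanish
by \eqref{eq:helmholtz}. Setting $y=y_0$ and using \eqref{eq:hyp} and
\eqref{eq:lipschitz}, we obtain
\begin{equation}\label{eq:approxwave}
|\psi_k(y)-\psi_k^{L_y}(y)|+|\cH_k\psi_k(y)|\lesssim e(y).
\end{equation}
For $y\in B(x,s)$ it follows that
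$|\psi_k(y)-\psi_k^{L_x}(y)|\lesssim e(y)+d_{x,s}(L_x,L_y)$. Hence, if $W_k$ is
the function in Lemma~\ref{lem:waves} for the fixed copy $L_x$, then
$s^j|\nabla^j(w_k-W_k)(x)|\lesssim\beta(x)$ for $0\le j\le3$. Also
$|V_k|\lesssim1$, because $|\psi_k|\le1$. Lemma~\ref{lem:waves} now gives
\begin{gather}
V_k=2\pi i\,(\ip ku,\,s\Omega^{t}k)+O(d^2+\beta),\qquad
|V_k|\lesssim\min\{1,d+\beta\},\label{eq:expand}\\
d\lesssim\beta+\sum_{k\in S}|V_k|\qquad\text{for every basis $S$ in $\cK$,}
\label{eq:recover}
\end{gather}
and $s^2|\nabla^2w_k|+s^3|\nabla^3w_k|\lesssim|V_k|^2+\beta$. We combine the
last bound with \eqref{eq:approxwave} and the equation
$4\pi i\,\partial_kw_k=-\Delta w_k+\chi_s*\cH_k\psi_k$. Because $r=s^2$, the
result is
\begin{equation}\label{eq:transport}
r|\partial_kV_k|+r|\nabla^2w_k|\lesssim|V_k|^2+\beta\lesssim d^2+\beta .
\end{equation}
In particular $r|\partial_kV_k|\lesssim|V_k|+\beta$. By Gr\"onwall's
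inequality, if $\ell$ is a line in the direction $k$ and
$x,y\in\ell\cap B_{12r}$, then
\begin{equation}\label{eq:gronwall}
|V_k(x)|\lesssim|V_k(y)|+\frac1r\int_{\ell\cap B_{12r}}\beta .
\end{equation}

\emph{Step 3: enlarging the ball.} We claim that
\begin{equation}\label{eq:enlarge}
\int_{B_{12r}}d\lesssim(\eta+\sigma)r^n .
\end{equation}
Choose $c>0$ with $(1+c)(1-c_0^2)^{1/2}\le1-c$, and let $r\le t\le t'\le12r$
with $t'\le(1+c)t$. Call a line \emph{central} if it meets $B_{(1-c)t}$. For
each $x\in B_{t'}$, Lemma~\ref{lem:transverse} with $\nu$ parallel to $x-x_0$
provides a basis $S$ in $\cK$ such that the lines through $x$ in the directions
$k\in S$ are all central. A central line $\ell$ meets $B_t$ in a segment of
length comparable to $r$. Averaging \eqref{eq:gronwall} over $y$ in that
segment and integrating over $x\in\ell\cap B_{t'}$ gives
\[
\int_{\ell\cap B_{t'}}|V_k|\lesssim\int_{\ell\cap B_t}|V_k|
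+\int_{\ell\cap B_{12r}}\beta .
\]
We integrate over the central lines in each direction $k\in\cK$ and use
\eqref{eq:beta}, \eqref{eq:expand}, and \eqref{eq:recover}, to obtain
$\int_{B_{t'}}d\lesssim\int_{B_t}d+\sigma r^n$. A bounded number of such steps
proves \eqref{eq:enlarge}.

\emph{Step 4: the quadratic terms.} Next we claim that
\begin{equation}\label{eq:quadratic}
\int_{B_{6r}}d^2\lesssim\tau r^n .
\end{equation}
The argument is modeled on Gagliardo's proof of the Sobolev inequality. Let
\[
F_k(x)=\frac1r\int_{(x+\R k)\cap B_{12r}}(d+\beta).
\]
This function is constant in the direction $k$, and by \eqref{eq:beta} and
\eqref{eq:enlarge} its integral over $k^\perp$ is $O((\eta+\sigma)r^{n-1})$. A
line that meets $B_{6r}$ meets $B_{12r}$ in a segment of length at least $r$,
so \eqref{eq:expand} and \eqref{eq:gronwall} give $|V_k|\lesssim F_k$ on
$B_{6r}$.

Let $m(x)=\max_G\min_{k\in G}|V_k(x)|$, where $G$ ranges over the linearly
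independent $n$-element subsets of $\cK$. The vectors $k$ with $|V_k(x)|>m(x)$
lie in a hyperplane. By Lemma~\ref{lem:transverse} some basis in $\cK$ avoids
that hyperplane, and so $d\lesssim\beta+m$ by \eqref{eq:recover}. Since
$d\le1$, on $B_{6r}$ we have
\[
d^2\le d^{n/(n-1)}\lesssim\beta+m^{n/(n-1)}
\lesssim\beta+\sum_G\prod_{k\in G}F_k^{1/(n-1)} .
\]
By the Loomis--Whitney inequality \eqref{eq:LW}, each product has integral
$O((\eta+\sigma)^{n/(n-1)}r^n)$. This proves \eqref{eq:quadratic}.

\emph{Step 5: a better copy.} Let $v_k=\operatorname{Im}w_k/(2\pi)$. By
\eqref{eq:beta}, \eqref{eq:expand}, \eqref{eq:transport}, and
\eqref{eq:quadratic},
\[
\int_{B_{6r}}\Big(|\ip ku-v_k|+s|\Omega^{t}k-\nabla v_k|
+r|\partial_kv_k|+s^2|\nabla^2v_k|\Big)\lesssim\tau r^n .
\]
After rescaling, Lemma~\ref{lem:korn} gives a skew-symmetric matrix $A$ and a
vector $a$ such that
\begin{equation}\label{eq:fit}
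\int_{B_{3r}}|u(x)-A(x-x_0)-a|\,dx\lesssim\tau r^n .
\end{equation}
Thus $H_k(x)=v_k(x)-\ip k{A(x-x_0)+a}$ has $L^1$ norm $O(\tau r^n)$ on
$B_{3r}$. Taylor's theorem, applied with steps of length $s\le r$ in the
coordinate directions, shows that
\[
\int_{B_{2r}}s|\nabla H_k|\lesssim\int_{B_{3r}}\big(|H_k|+s^2|\nabla^2H_k|\big)
\lesssim\tau r^n .
\]
Because $\nabla H_k=\nabla v_k-A^{t}k$ and $\cK$ spans $\R^n$, we deduce that
\begin{equation}\label{eq:fitrot}
\int_{B_{2r}}s|\Omega-A|\lesssim\tau r^n .
\end{equation}
Furthermore, $|u|\le d$, so \eqref{eq:enlarge} and \eqref{eq:fit} give
$r|A|\lesssim\eta+\tau$. Hence $r|A|^2\lesssim\tau$.

Let $\gamma_1y=x_0+a+\exp(A)(y-x_0)$. For $x\in B_{2r}$,
Lemma~\ref{lem:waves}(2) gives
\[
d_{x,s}(L_x,\gamma_1^{-1}\Lambda)\lesssim
|u(x)-A(x-x_0)-a|+s|\Omega(x)-A|+r|A|^2+d(x)^2 .
\]
By \eqref{eq:quadratic}, \eqref{eq:fit}, and \eqref{eq:fitrot}, the integral of
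the right side over $B_{2r}$ is $O(\tau r^n)$. Replacing $s$ with $\sqrt{2r}$
costs at most a factor of $\sqrt2$, so $\eta(2r)\lesssim\tau$.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{lem:mean}
For every $x$ and $R\ge1$, there is a copy $L(x,R)$ such that
\[
\frac1{R^n}\int_{B(x,R)}d_y\big(L_y,L(x,R)\big)\,dy
\lesssim\frac1{R^{n-1}}\int_{B(x,60R)}e .
\]
\end{lemma}

\begin{proof}
Let $m=R^{-n}\int_{B(x,60R)}e$. We may assume that $Rm$ is less than any given
constant, since otherwise the lemma is trivial. By the Hardy--Littlewood
maximal inequality, some $x_0\in B(x,R)$ satisfies
$\int_{B(x_0,t)}e\lesssim mt^n$ for all $t\le59R$. Use this point as the center
in Proposition~\ref{prop:doubling}. Taking $L=L_{x_0}$ in the definition of
$\eta(1)$, we find a constant $C$ such that
\[
\eta(1)\le Cm\quad\text{and}\quad
\eta(2r)\le C\big(\eta(r)^{n/(n-1)}+rm\big)\quad\text{for $1\le r\le4R$.}
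\]
If $4C^nRm\le1$, then $(Crm)^{n/(n-1)}\le rm$ in this range, and by induction
$\eta(r)\le Crm$ whenever $r\le4R$ is a power of $2$. Choose such an $r$ with
$r\ge2R$. Then $B(x,R)\subseteq B(x_0,r)$ and $d_y\le d_{y,\sqrt r}$, so the
copy attaining $\eta(r)$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Take $L=L(x_0,2R)$. Given $x\in B(x_0,R)$, choose $J$ with $R/2<2^J\le R$, and
for $0\le j\le J$ set $L^{(j)}=L(x,2^j)$ and
$\delta_j=2^{-j(n-1)}\int_{B(x,60\cdot2^j)}e$. For $y\in B(x,1)$ we have
$d_x(L_x,L^{(0)})\le2e(y)+2d_y(L_y,L^{(0)})$, and averaging gives
$d_x(L_x,L^{(0)})\lesssim\delta_0$. Lemmas~\ref{lem:constant}
and~\ref{lem:mean} and the triangle inequality through $L_y$ give
\[
d_x(L^{(j)},L^{(j+1)})\lesssim\delta_j+\delta_{j+1}
\quad\text{and}\quad
d_x(L^{(J)},L)\lesssim\delta_J+\frac1{R^{n-1}}\int_{B(x_0,120R)}e .
\]
Now add these bounds. The sum of $2^{-j(n-1)}$ over the $j\ge0$ with
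$60\cdot2^j\ge|x-y|$ is $O((1+|x-y|)^{1-n})$, which proves the theorem.
\end{proof}

\section{Stability of $\Lambda_{24}$}\label{sec:stability}

We return to a packing $X\subset\R^{24}$. By \eqref{eq:field},
Theorem~\ref{thm:rigidity} applies to its field $L_x$ with $e$ a constant
multiple of $q$. Use it on $B(x,2R)$, where $R\ge1$, and average
\eqref{eq:gap} over $B(p,1)$. We obtain a copy $L$ such that
\begin{equation}\label{eq:potential}
\gap_{X,L}(p)\lesssim\int_{B(x,240R)}\frac{q(y)}{(1+|p-y|)^{23}}\,dy
\qquad\text{for $p\in(X\cup L)\cap B(x,R)$.}
\end{equation}
For every $y$, the sum of $(1+|p-y|)^{-23}$ over these points $p$ is $O(R)$.
Therefore
\begin{equation}\label{eq:both}
\frac1R\sum_p\gap_{X,L}(p)+\max_p\,\gap_{X,L}(p)\lesssim\int_{B(x,240R)}q .
\end{equation}
The Gaussian $e^{-\pi|y|^2/R^2}$ is bounded below on $B(0,240R)$, so
\eqref{eq:both} and Lemma~\ref{lem:gauss} prove our first stability theorem.

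\begin{theorem}\label{thm:local}
There are constants $C$ and $R_0$ such that for every packing
$X\subset\R^{24}$ and every $R\ge R_0$, some copy $L$ of the Leech lattice
satisfies
\[
\sum_p\gap_{X,L}(p)\le CR\Big(D_R(X)+\frac1R\Big)
\quad\text{and}\quad
\max_p\,\gap_{X,L}(p)\le C\Big(D_R(X)+\frac1R\Big),
\]
where $p$ ranges over the points of $X\cup L$ with $|p|\le R$.
\end{theorem}

Now let $U$, $T$, and $\eps$ be as in Lemma~\ref{lem:convex}. Integrating
\eqref{eq:both} over the $x$ with $B(x,240R)\subseteq U$ shows that these
points contribute $O(R\int_Uq)$ to the integral of $\err_1$ and
$O(R^{24}\int_Uq)$ to that of $\err_\infty$. By \eqref{eq:collar}, the other
points of $U$ form a set of volume $O(R\vol(U)/T)$, and both errors are $O(1)$
everywhere. Thus Lemma~\ref{lem:convex} gives the second theorem.

\begin{theorem}\label{thm:density}
There is a constant $C$ with the following property. Let $U\subset\R^{24}$ be a
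convex body containing a ball of radius $T\ge1$, let $\eps\ge0$, and let $X$ be
a packing with at least $(1-\eps)\vol(U)$ points in $U$. Then for all $R\ge1$,
the averages of $\err_1(x,R)$ and $\err_\infty(x,R)$ over $x\in U$ are at most
$CR(\eps+1/T)$ and $CR^{24}(\eps+1/T)$, respectively.
\end{theorem}

\section{Uniqueness of $\Lambda_{24}$}\label{sec:unique}

We first show that square-summable displacements do not change the limiting
deficit.

\begin{lemma}\label{lem:count}
Suppose a packing $X$ arises from a copy $L$ by deleting $N_-$ points, moving
each remaining point $p$ to $p+u(p)$ with $\sum|u(p)|^2<\infty$, and inserting
$N_+$ points. Then $D_R(X)\to N_--N_+$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\varphi_R(x)=e^{-\pi|x|^2/R^2}$, and set $u(p)=0$ at the deleted points.
We have $D_R(L)\to0$ by Poisson summation, and $\varphi_R\to1$ pointwise. It
therefore suffices to show that
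$\sum_{p\in L}(\varphi_R(p+u(p))-\varphi_R(p))\to0$. By Taylor's theorem this
sum is
\[
\sum_{p\in L}\ip{u(p)}{\nabla\varphi_R(p)}+O\Big(R^{-2}\sum_p|u(p)|^2\Big).
\]
Using \eqref{eq:eutactic}, we reduce to showing that
$\sum_p\ip{u(p)}v\,\partial_v\varphi_R(p)\to0$ for each minimal vector $v$ of
$L$.

Partition $L$ into rows $\ell=p+\Z v$, and let
$M(\ell)=\sup_{p\in\ell}|\ip{u(p)}v|$. On each row,
$\sum_{p\in\ell}|\partial_v\varphi_R(p)|\lesssim1$ for $R\ge1$, each term of
this sum tends to $0$ as $R\to\infty$, and $u(p)\to0$ as $|p|\to\infty$. Hence
the contribution of $\ell$ is $O(M(\ell))$ and tends to $0$. By dominated
convergence, we need only prove that $\sum_\ell M(\ell)<\infty$.

All but finitely many rows contain no deleted point. On such a row the packing
condition $|v+u(p+v)-u(p)|\ge|v|$ gives
\[
\ip{u(p+v)-u(p)}v\ge-\tfrac12|u(p+v)-u(p)|^2 .
\]
Summing this inequality over the half-row before a given point bounds
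$\ip uv$ at that point from below, and summing over the half-row after it gives
a bound from above. Thus $M(\ell)\le2\sum_{p\in\ell}|u(p)|^2$, which is
summable over $\ell$.
\end{proof}

Let $X$ be any packing, and let $D=\liminf_{R\to\infty}D_R(X)$. By
Lemma~\ref{lem:gauss} and monotone convergence, $D\ge0$ and $\int q\lesssim D$.
If $D=\infty$, then $D_R(X)\to\infty$. Suppose that $D$ is finite. Apply
Theorem~\ref{thm:rigidity} on balls $B(0,R)$ with $R\to\infty$, and pass to a
convergent subsequence of the resulting copies. As in \eqref{eq:potential}, the
limit $L$ satisfies
\[
\gap_{X,L}(p)\lesssim\int_{\R^{24}}\frac{q(y)}{(1+|p-y|)^{23}}\,dy
\qquad\text{for all $p\in X\cup L$.}
\]
The sum $\sum_p(1+|p-y|)^{-46}$ is bounded uniformly in $y$, so Minkowski's
inequality gives
\[
\Big(\sum_{p\in X\cup L}\gap_{X,L}(p)^2\Big)^{1/2}\lesssim\int q\lesssim D .
\]
If $D=0$, then $X=L$. In any case only finitely many points have gap at least
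$1/2$, and the others pair off between $X$ and $L$ with square-summable
displacements. Lemma~\ref{lem:count} then shows that $D_R(X)$ converges to an
integer, and it also supplies the converse. We have proved the following
theorem.

\begin{theorem}\label{thm:unique}
For every packing $X\subset\R^{24}$, the limit
$D(X)=\lim_{R\to\infty}D_R(X)$ exists and lies in
$\{0,1,2,\dots\}\cup\{\infty\}$. It is $0$ if and only if $X$ is a copy of the
Leech lattice. It is finite if and only if $X$ arises from a copy by deleting
finitely many points, displacing the others by a square-summable family of
vectors, and inserting finitely many points. In that case $D(X)$ is the number
deleted minus the number inserted.
\end{theorem}

\section{Sharpness of the bounds}\label{sec:examples}

The examples below are variants of the polycrystal in \cite[Example~1.8]{BRR}.

\begin{proposition}\label{prop:sharp}
There is a $c>0$ such that for $0<\eps\le c$ and $R\ge60$ the following hold.
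Some periodic packing of density at least $1-\eps$ has $\err_1(x,R)$ at least
$c\min\{1,\eps R\}$ on average over $x$, and some such packing has
$\err_\infty(x,R)$ at least $c\min\{1,\eps R^{24}\}$ on average.
\end{proposition}

\begin{proof}
Fix $v\notin\Lambda_{24}$, and let $T\ge60$ be a multiple of $\sqrt8$. Fill the
slab $jT\le x_1\le(j+1)T-2$ with the points of $\Lambda_{24}$ for even $j$ and
those of $\Lambda_{24}+v$ for odd $j$. The result is a periodic packing $X$ of
density $1-O(1/T)$, and so we can take $T$ comparable to $1/\eps$.

Let $r=\min\{R,T\}/10$, and let $y$ and $y'$ be at distance $2r$ on opposite
sides of a point in a hyperplane $x_1=jT$, with $y$ in an even slab. The balls
$B(y,r+4)$ and $B(y',r+4)$ lie in the two adjacent slabs. For any copy $L$, let
$\Sigma$ be the sum of $\gap_{X,L}$ over the points of $X$ in these balls. By
Lemmas~\ref{lem:twocopies} and~\ref{lem:constant}, both
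$d_{y,r}(\Lambda_{24},L)$ and $d_{y',r}(\Lambda_{24}+v,L)$ are
$O(\Sigma/r^{24})$. On the other hand,
$d_{y,r}(\Lambda_{24},\Lambda_{24}+v)\gtrsim1$ by \eqref{eq:move}. Using
\eqref{eq:metrics} and the triangle inequality, we obtain
$\Sigma\gtrsim r^{24}$.

If $R\le T$, then $B(x,R)$ contains such a pair of balls whenever $x$ is within
$R/10$ of one of the hyperplanes, which accounts for a proportion
$\gtrsim R/T$ of all $x$. If $R>T$, then every $B(x,R)$ contains
$\gtrsim(R/T)^{24}$ disjoint pairs. This proves the first assertion.

For the second, delete $m\Lambda_{24}$ from $\Lambda_{24}$, where
$m=\lceil\eps^{-1/24}\rceil$. Every copy has a point within $\sqrt2$ of each
deleted point, and its gap is at least $2-\sqrt2$. The ball $B(x,R-\sqrt2)$
contains a deleted point for a proportion $\gtrsim\min\{1,(R/m)^{24}\}$ of all
$x$.
\end{proof}

The same arguments show that Theorem~\ref{thm:local} is sharp. Two half-spaces
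filled as above have deficit $O(R^{23})$ and total gap $\gtrsim R^{24}$, while
a single deleted point gives a bounded deficit and maximal gap at least
$2-\sqrt2$.

\section{The case of $E_8$}\label{sec:E8}

In $\R^8$, let a packing have minimal distance at least $\sqrt2$, and use $R^8$
in place of $R^{24}$ in the definitions of $D_R$ and $\err_1$.
Section~\ref{sec:rigidity} needs no change, and we list the changes elsewhere.

We use Viazovska's function \cite[Theorem~3]{V}. It has the properties in
Theorem~\ref{thm:magic} with $\sqrt2$ in place of $2$ and with roots at
$\sqrt{2j}$ for $j\ge1$; for the simple root at $\sqrt2$, see also
\cite[\S2.2]{BRR}. Neutral functions are now those whose Fourier transforms
vanish when $|\xi|^2\in\{2,4,6,\dots\}$, and in Lemma~\ref{lem:squares} we take
$Z(\xi)=\sin(\pi|\xi|^2/2)/|\xi|^2$.

In Lemma~\ref{lem:compact} there is no need to exclude vectors of norm $2$,
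because $E_8$ is the only even unimodular lattice in $\R^8$. In
Lemma~\ref{lem:star} all the inner products are halved. An orthogonal pair of
roots has $12$ common neighbors, so the first two paragraphs of the proof give
$[u,v]=0$ for all roots $u$ and $v$, and we finish by taking $\Phi$ to be the
whole root system. In Proposition~\ref{prop:linear} we use the root $e_1+e_2$
and its neighbors $e_i\pm e_j$ with $i\le2<j$. The covering radius is $1$, and
the constant in \eqref{eq:eutactic} is $60$. The kernel in
\eqref{eq:potential} becomes $(1+|p-y|)^{-7}$, which is again square-summable.
Finally, in Proposition~\ref{prop:sharp} we let $T$ be even, and a deleted
point causes a gap of at least $\sqrt2-1$.

\begin{theorem}\label{thm:E8}
Theorems~\ref{thm:local}, \ref{thm:density}, and~\ref{thm:unique} and
Proposition~\ref{prop:sharp} hold for $E_8$ in $\R^8$, with $R^8$ in place of
$R^{24}$.
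\end{theorem}

\appendix
\section{Background}\label{app:background}

This appendix states the results used without proof.

The Leech lattice is, up to isometry, the only even unimodular lattice in
$\R^{24}$ with no vectors of norm $2$, and its covering radius is $\sqrt2$
\cite[Chapters~12 and~23]{CS}. In the standard coordinates
\cite[Chapter~4, \S11]{CS} it contains $\sqrt8\,\Z^{24}$. Its minimal vectors
have length $2$, and after multiplication by $\sqrt8$ they consist of all the
vectors of shape $(\pm4,\pm4,0^{22})$ together with certain vectors of shapes
$(\pm2^8,0^{16})$ and $(\mp3,\pm1^{23})$. The automorphism group acts
transitively on them, and they contain a basis \cite[\S8]{CK}. For each
orthogonal pair of minimal vectors, exactly $44$ minimal vectors have inner
product $2$ with both \cite[Table~1]{CK}. Finally, by \cite[\S6.3]{CK},
\begin{equation}\label{eq:eutactic}
\sum_{v\in\cM}\ip xv\ip yv=32760\,\ip xy\qquad\text{for all $x,y\in\R^{24}$.}
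\end{equation}

\begin{theorem}[Cohn, Kumar, Miller, Radchenko, and Viazovska
{\cite[\S4]{CKMRV}}]\label{thm:magic}
There is a real, radial Schwartz function $f$ on $\R^{24}$ such that
$f(0)=\widehat f(0)=1$, $\widehat f\ge0$, and $f(x)\le0$ for $|x|\ge2$. Both
$f$ and $\widehat f$ vanish at the radii $\sqrt{2j}$ with $j=2,3,\dots$, and
$f$ has no other roots of radius at least $2$. The radial derivative of $f$ at
$2$ is $-1/16380$.
\end{theorem}

The Loomis--Whitney inequality \cite{LW}, in the form due to Gagliardo
\cite{G}, says that if $k_1,\dots,k_n$ are linearly independent and $F_i\ge0$
is a measurable function on $\R^n$ that is constant in the direction $k_i$,
then
\begin{equation}\label{eq:LW}
\int_{\R^n}\prod_{i=1}^nF_i^{1/(n-1)}\le
C\prod_{i=1}^n\Big(\int_{k_i^\perp}F_i\Big)^{1/(n-1)},
\end{equation}
where $C$ depends only on the directions. The Hardy--Littlewood maximal
inequality \cite[Chapter~I]{St} says that for integrable $F\ge0$ and
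$\lambda>0$, the set of $x$ such that $\int_{B(x,t)}F>\lambda t^n$ for some
$t>0$ has volume at most $C_n\lambda^{-1}\int F$.

\end{document}
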